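\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\TT}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title[On persistent nodal hypersurfaces]{On persistent nodal hypersurfaces of flat tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bourgain and Rudnick proved that toral eigenfunctions of large eigenvalue
cannot vanish on a fixed real-analytic hypersurface with nonzero
Gauss-Kronecker curvature. We give a short, self-contained proof, valid in
every dimension. It consists of dividing each eigenfunction by its largest
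term at a suitable complex point and passing to the limit in a contour
integral. The only property of the lattice of frequencies used in this limit
is discreteness.

The argument yields more: a connected real-analytic hypersurface of the
standard torus lies in nodal sets of arbitrarily large eigenvalue if and only
if it lies in one nodal set and is a cylinder in the direction of a closed
geodesic.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and statement of results}

Let $d\geq 2$ and write $e(t)=e^{2\pi i t}$. An eigenfunction of the Laplacian
on $\TT^d=\R^d/\Z^d$, with eigenvalue $4\pi^2\lambda^2$, is a nonzero sum
\begin{equation}\label{eq:eigenfunction}
\varphi(x)=\sum_{\substack{\xi\in\Z^d\\ |\xi|=\lambda}} a_\xi\, e(\ip{\xi}{x}),
\qquad a_\xi\in\C .
\end{equation}
Its frequencies are the $\xi$ with $a_\xi\neq0$. By a hypersurface we mean a
nonempty real-analytic submanifold of codimension one, which may be an
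arbitrarily small patch. We call a hypersurface {\em persistent} if
eigenfunctions with arbitrarily large $\lambda$ vanish on it. This paper is
concerned with deciding which hypersurfaces are persistent.

\subsection{Curved hypersurfaces}
Our purpose is to give a simple proof of the main result of \cite{BR11}:

\begin{theorem}[Bourgain and Rudnick]\label{thm:BR}
Suppose that the Gauss-Kronecker curvature of the real-analytic hypersurface
$\Sigma\subset\TT^d$ is nowhere zero. Then there exists $\lambda_\Sigma>0$
such that no eigenfunction with $\lambda\geq\lambda_\Sigma$ vanishes
identically on $\Sigma$.
\end{theorem}

For $d=2,3$ this also follows from the same authors' lower bounds for the
$L^2$-norm of the restriction to $\Sigma$ \cite{BR09,BR12}, and for $d=2$ they
gave a further proof based on the abc theorem in function fields
\cite[Appendix~A]{BR11}. The corresponding upper bound for restrictions was
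recently obtained in all dimensions by Gao, Zhang and Zhang \cite{GZZ}, but it
does not address vanishing. For general $d$, the only earlier proof of
Theorem~\ref{thm:BR} that we know of is the original one.

\subsection{Cylinders}
It costs nothing to work on an arbitrary flat torus $\R^d/\Gamma$, where the
sum in \eqref{eq:eigenfunction} runs over the lattice $\Lambda$ dual to
$\Gamma$. Call $\Sigma\subset\R^d/\Gamma$ a {\em rational cylinder} if some
nonzero $k\in\Gamma$ is tangent to $\Sigma$ at every point. What we prove is:

\begin{theorem}\label{thm:cylinder}
Every connected persistent hypersurface in a flat torus of dimension $d\geq2$
is a rational cylinder.
\end{theorem}

Theorem~\ref{thm:BR} follows on applying this to a connected component of
$\Sigma$. Indeed, the Gauss map of a rational cylinder takes values in the
$(d-2)$-dimensional sphere $S^{d-1}\cap k^\perp$, so its Jacobian, the
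Gauss-Kronecker curvature, is identically zero.

Examples of persistent cylinders which are not flat were given in
\cite[\S1.2]{BR11}. Together with Theorem~\ref{thm:cylinder}, their
construction leads to a complete description on the standard torus:

\begin{corollary}\label{cor:classification}
A connected hypersurface in $\TT^d$ is persistent if and only if it is a
rational cylinder and at least one eigenfunction vanishes on it.
\end{corollary}

For $d=2$ this says that the persistent curves are the segments of closed
geodesics, which is \cite[Theorem~1.1]{BR11}. (For other analytic metrics on
the two-torus a persistent curve need not be geodesic, see Wu and Xiao
\cite{WX}.) We can also locate the frequencies of the eigenfunctions that
vanish on a cylinder:

\begin{corollary}\label{cor:frequencies}
Let $\Sigma\subset\TT^d$ be a connected hypersurface which is not flat, and
let $V\subset\R^d$ be the space of vectors tangent to $\Sigma$ at every point.
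There is a constant $C_\Sigma$ such that $\dist(\xi,V)\leq C_\Sigma$ for every
frequency $\xi$ of every eigenfunction vanishing on $\Sigma$.
\end{corollary}

In particular, for any closed cap of $S^{d-1}$ disjoint from $V$ and all large
$\lambda$, the coefficients $a_\xi$ with $\xi/|\xi|$ in the cap are zero. This
sharpens \cite[Theorem~1.3]{BR11}, which gives rapid decay on some cap.

\subsection{About the proof}
We borrow our starting point from \cite{BR11}. An eigenfunction vanishing on
$\Sigma$ also vanishes on a complexification $X$ of $\Sigma$, and moving the
imaginary part of the variable in the direction $-\xi$ damps all other terms
of \eqref{eq:eigenfunction} relative to the one with frequency $\xi$.
Bourgain and Rudnick make this move from $\im z=0$, where only a cap of
directions is known to be available inside $X$. They treat the frequencies in
that cap by a mean-square estimate, which rests on a study of stationary
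points, a cluster decomposition of the lattice points on a sphere, and an
induction on dimension. A second argument, using reflections and the
curvature, then enlarges the cap until it covers the sphere.

We make two changes. First, we start from an {\em interior} point $y$ of the
set $\im X$. From there every direction is available, so we are free to work
with the term that is largest at height $y$, and there is no cap to enlarge.
Second, after division by that term all coefficients are bounded, so we can
take a limit instead of estimating a mean square. The limit is a nonzero
trigonometric polynomial (\S\ref{sec:lattice}), and the residue theorem shows
that it vanishes on a ball unless $X$ contains a piece of a line with real
direction (\S\ref{sec:lines}). At a generic point of $X$, such a line exists
only if $\Sigma$ is a rational cylinder (\S\ref{sec:geometry}). No result of
\cite{BR11} is used. Since we argue by compactness, we obtain no explicit
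value for $\lambda_\Sigma$.

The auxiliary lemmas have familiar antecedents. Lemma~\ref{lem:finite} is a
qualitative substitute for the cluster theorems of Jarn\'{\i}k \cite{Jarnik}
and Connes \cite{Connes}. Up to scaling, $\im X$ is a piece of an amoeba
\cite{GKZ}. Comparing the sizes of monomials at a given height is routine in
that subject, and the computation in Lemma~\ref{lem:interior} is the usual one
for the critical points of the amoeba map \cite{Mikhalkin}. The use of
vanishing subsums in Lemma~\ref{lem:subsums} is the standard way to find the
cosets of subtori in a subvariety of $(\C^*)^d$, see \cite{Laurent,AS}.

\section{Lattice points on a sequence of spheres}\label{sec:lattice}

The following is all that we need to know about lattice points.

\begin{lemma}\label{lem:finite}
Let $\xi_1,\xi_2,\dots\in\R^d$, and let $S$ be the set of $n\in\Lambda$ such
that $|\xi_j+n|=|\xi_j|$ for all but finitely many $j$. Then $S$ is finite.
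\end{lemma}

\begin{proof}
The condition $|\xi_j+n|=|\xi_j|$ can be written as
\begin{equation}\label{eq:sphere}
|n|^2=-2\ip{n}{\xi_j}.
\end{equation}
Choose $n_1,\dots,n_r\in S$ with the same linear span as $S$, and $J$ such
that all of them satisfy \eqref{eq:sphere} for $j\geq J$. Then
$\ip{n}{\xi_j}=\ip{n}{\xi_J}$ for $j\geq J$ when $n$ is one of
$n_1,\dots,n_r$, and by linearity for every $n\in S$. Given $n\in S$, we take
$j$ large in \eqref{eq:sphere} and get $|n|^2=-2\ip{n}{\xi_J}$. Thus $S$ lies
in the ball $|n|\leq2|\xi_J|$.
\end{proof}

\section{Two geometric lemmas}\label{sec:geometry}

\subsection{The complexification of $\Sigma$}
From now on $\Sigma\subset\R^d/\Gamma$ is a connected hypersurface. Lift a
small piece of it to $\R^d$. After permuting the coordinates, this piece is a
graph $x_d=f(x')$, where $x'=(x_1,\dots,x_{d-1})$ and $f$ extends
holomorphically to a polydisc $U\subset\C^{d-1}$ with real center. Put
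\[
\rho(z)=z_d-f(z'),\qquad X=\{z\in U\times\C:\ \rho(z)=0\}.
\]
Thus $X$ is a connected complex manifold, parametrized by $U$.

We extend $\ip{\cdot}{\cdot}$ bilinearly to $\C^d$, so that trigonometric
polynomials (always with frequencies in $\Lambda$) become entire functions.
By the identity theorem, applied on $U$ and on $\Sigma$, a trigonometric
polynomial vanishes on $\Sigma$ if and only if it vanishes on $X$.

\subsection{Imaginary parts}

\begin{lemma}\label{lem:interior}
If $f$ is not affine and $X'$ is a nonempty open subset of $X$, then
$\im X'=\{\im z: z\in X'\}$ has an interior point in $\R^d$.
\end{lemma}

\begin{proof}
Some derivative $\partial f/\partial z_l$ is not constant on $U$. By the open
mapping theorem it takes a non-real value at some $z'=x'+iy'$ with
$(z',f(z'))\in X'$. At that point the Jacobian of
\[
\im\big(z',f(z')\big)=\big(y',\ \im f(x'+iy')\big)
\]
with respect to the $d$ real variables $(y',x_l)$ equals
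$\im(\partial f/\partial z_l)\neq0$. Now apply the inverse function theorem.
\end{proof}

\subsection{Ruled points}
Call $p\in X$ a {\em ruled point} if there is a nonzero {\em real} vector $v$
such that $p+sv\in X$ for all sufficiently small $s\in\C$.

\begin{lemma}\label{lem:subsums}
Suppose that a nonzero trigonometric polynomial vanishes on $\Sigma$, and that
$\Sigma$ is not a rational cylinder. Then some nonempty open subset $X'$ of
$X$ contains no ruled point.
\end{lemma}

\begin{proof}
Among the nonzero trigonometric polynomials vanishing on $X$, let
\[
P(z)=\sum_{\alpha\in A}c_\alpha\, e(\ip{\alpha}{z})
\]
have the fewest terms. None of the finitely many nonempty proper subsums of
$P$ vanishes identically on $X$. As $X$ is connected, the open set
$X'\subset X$ where they are all nonzero is nonempty.

Suppose that $p\in X'$ is ruled, with direction $v$. Then for small $s$,
\[
0=P(p+sv)=\sum_{\tau\in\R}e(\tau s)
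\sum_{\substack{\alpha\in A\\ \ip{\alpha}{v}=\tau}}c_\alpha\,e(\ip{\alpha}{p}).
\]
Distinct exponentials are linearly independent, so each inner sum is zero.
Since $p\in X'$, only one value of $\tau$ can occur. In other words, $k=v$
solves the linear system
\begin{equation}\label{eq:system}
\ip{\alpha-\beta}{k}=0,\qquad \alpha,\beta\in A .
\end{equation}
In a basis of $\Gamma$ this system has integer coefficients, so it also has a
nonzero solution $k\in\Gamma$.

By \eqref{eq:system}, $|P(x+tk)|=|P(x)|$ for real $x$ and $t$, so $P$ vanishes
on $\Sigma+\R k$. If $k$ were transverse to $\Sigma$ at some point, this set
would have nonempty interior, forcing $P=0$. Hence $k$ is everywhere tangent
to $\Sigma$, contrary to our assumption.
\end{proof}

\section{Finding lines in the complexification}\label{sec:lines}

We now show that persistence produces ruled points.

\begin{proposition}\label{prop:ray}
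Suppose that $\Sigma$ is persistent. For every $y\in\R^d$ there is a unit
vector $v\in\R^d$ such that each $p\in X$ with $\im p=y+tv$, $t>0$, is a ruled
point.
\end{proposition}

The proof occupies the rest of this section.

\subsection{Dividing by the largest term}
Take eigenfunctions $\varphi_j$ vanishing on $\Sigma$, with
$\lambda_j\to\infty$. In the expansion
\[
\varphi_j(z+iy)=\sum_{|\xi|=\lambda_j}
\big(a_{j,\xi}\,e^{-2\pi\ip{\xi}{y}}\big)\,e(\ip{\xi}{z}),
\]
let $\xi_j$ be a frequency whose coefficient has the largest modulus. Dividing
by the corresponding term, we get a finite sum
\begin{equation}\label{eq:Gj}
G_j(z)=\sum_{n\in\Lambda}b_j(n)\,e(\ip{n}{z}),
\qquad b_j(0)=1,\quad |b_j(n)|\leq1,
\end{equation}
which vanishes whenever $z+iy\in X$. Set $v_j=-\xi_j/\lambda_j$. If
$b_j(n)\neq0$ then $|\xi_j+n|=|\xi_j|$, so by \eqref{eq:sphere},
\begin{equation}\label{eq:positive}
\ip{n}{v_j}=\frac{|n|^2}{2\lambda_j}\geq0
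\qquad\text{whenever } b_j(n)\neq0 .
\end{equation}

Passing to a diagonal subsequence, we may assume that $v_j$ converges to a
unit vector $v$, and that $b_j(n)$ converges to some $b(n)$ for each
$n\in\Lambda$. If $b(n)\neq0$ then $b_j(n)\neq0$ for all large $j$. By
Lemma~\ref{lem:finite} there are only finitely many such $n$. As $b(0)=1$,
\[
G(x)=\sum_{n\in\Lambda}b(n)\,e(\ip{n}{x})
\]
is a {\em nonzero trigonometric polynomial}. Letting $j\to\infty$ in
\eqref{eq:positive} gives
\begin{equation}\label{eq:orthogonal}
\ip{n}{v}=0\qquad\text{whenever } b(n)\neq0 .
\end{equation}

\subsection{A contour integral}
Suppose that $p=x_0+i(y+tv)\in X$, with $x_0\in\R^d$ and $t>0$, is not a ruled
point. We will reach a contradiction by showing that $G$ vanishes near $x_0$.

For real $x$ and complex $s$, put
\[
h(x,s)=\rho(x+iy+sv),\qquad h_j(x,s)=\rho(x+iy+sv_j).
\]
By our assumption on $p$, the holomorphic function $h(x_0,\cdot)$ has an
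isolated zero at $s=it$. Choose a closed disc $D\subset\{\im s>0\}$ centered
at $it$, so small that $h(x_0,\cdot)$ is holomorphic near $D$ and has no zero
on $\partial D$. By compactness, the same is true of $h(x,\cdot)$ and
$h_j(x,\cdot)$ for all $x$ in a closed ball $B\subset\R^d$ centered at $x_0$
and all large $j$; we discard the other $j$. Define
\[
K=\frac1{2\pi i}\,\frac{\partial_s h}{h},\qquad
K_j=\frac1{2\pi i}\,\frac{\partial_s h_j}{h_j}.
\]
Since $v_j\to v$, we have $K_j\to K$ uniformly on $B\times\partial D$, and
likewise for each derivative in $x$.

The integral of $K(x,\cdot)$ over $\partial D$ counts the zeros of
$h(x,\cdot)$ in $D$. It is continuous in $x$ and positive at $x_0$, so there
is an integer $m\geq1$ with
\begin{equation}\label{eq:count}
\oint_{\partial D}K(x,s)\,ds=m,\qquad x\in B .
\end{equation}
On the other hand, the poles of $K_j(x,\cdot)$ in $D$ are simple, and at each
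of them $x+iy+sv_j\in X$, so that $G_j(x+sv_j)=0$. Hence by Cauchy's theorem
\begin{equation}\label{eq:cauchy}
\oint_{\partial D}G_j(x+sv_j)\,K_j(x,s)\,ds=0,\qquad x\in B .
\end{equation}

\subsection{Passing to the limit}
Multiply \eqref{eq:cauchy} by a smooth function $\psi(x)$ supported in the
interior of $B$, integrate in $x$, and insert \eqref{eq:Gj}. This gives
\begin{equation}\label{eq:tested}
\sum_{n\in\Lambda}b_j(n)\oint_{\partial D}e(s\ip{n}{v_j})
\left(\int_B\psi(x)K_j(x,s)\,e(\ip{n}{x})\,dx\right)ds=0 .
\end{equation}
Since $\im s>0$ on $\partial D$, \eqref{eq:Gj} and \eqref{eq:positive} show
that
\[
|b_j(n)\,e(s\ip{n}{v_j})|\leq1 .
\]
Integrating by parts $d+1$ times, we see that the inner integral in
\eqref{eq:tested} is $O((1+|n|)^{-d-1})$, uniformly in $j$ and $s$. This bound
is summable over $\Lambda$, so by dominated convergence we may let
$j\to\infty$ term by term. By \eqref{eq:orthogonal}, the factor
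$b_j(n)e(s\ip{n}{v_j})$ tends to $b(n)$. Using \eqref{eq:count}, we are left
with
\[
0=\int_B\psi(x)G(x)\oint_{\partial D}K(x,s)\,ds\,dx
=m\int_B\psi(x)G(x)\,dx .
\]
As $\psi$ is arbitrary, $G$ vanishes on the ball $B$, which is impossible for
a nonzero trigonometric polynomial. This proves Proposition~\ref{prop:ray}.
\qed

\section{Proof of Theorem~\ref{thm:cylinder}}

Suppose that $\Sigma$ is persistent and is not a rational cylinder.
Lemma~\ref{lem:subsums} provides a nonempty open set $X'\subset X$ without
ruled points. In particular $f$ is not affine, since for $d\geq2$ every point
of a complexified real hyperplane is ruled. By Lemma~\ref{lem:interior},
$\im X'$ has an interior point $y$. Let $v$ be the vector that
Proposition~\ref{prop:ray} attaches to $y$. For small $t>0$ there is a point
$p\in X'$ with $\im p=y+tv$, and by the proposition $p$ is ruled. This
contradiction proves Theorem~\ref{thm:cylinder}, and with it
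Theorem~\ref{thm:BR}. \qed

\section{Cylinders: Proof of the corollaries}

\subsection{Splitting an eigenfunction}
We return to $\TT^d$. Let $V$ be the space of vectors everywhere tangent to
$\Sigma$, and $W=V^\perp$. Given an eigenfunction \eqref{eq:eigenfunction}
vanishing on $\Sigma$, write
\[
\varphi=\sum_{\eta\in V}\varphi_\eta,\qquad
\varphi_\eta(x)=\sum_{\xi\in\eta+W}a_\xi\,e(\ip{\xi}{x}).
\]
If $x\in\Sigma$ then $x+v\in\Sigma$ for all small $v\in V$, as one sees by
following the flows of these constant tangent vector fields. Therefore
\[
0=\varphi(x+v)=\sum_\eta e(\ip{\eta}{v})\,\varphi_\eta(x),
\]
and by linear independence of the exponentials, {\em each $\varphi_\eta$
vanishes on $\Sigma$}.

\subsection{Proof of Corollary~\ref{cor:classification}}
Necessity is Theorem~\ref{thm:cylinder}. Conversely, suppose that
$0\neq k\in V\cap\Z^d$ and that the eigenfunction $\varphi$ vanishes on
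$\Sigma$. Choose $\eta$ with $\varphi_\eta\neq0$. For each integer $N$, the
function $e(N\ip{k}{x})\varphi_\eta(x)$ vanishes on $\Sigma$, and its
frequencies $\xi+Nk$ all have squared length
\[
\lambda^2+2N\ip{\eta}{k}+N^2|k|^2 .
\]
It is thus an eigenfunction, and its eigenvalue tends to infinity with $N$.
(Its real or imaginary part gives a real-valued one.) \qed

\subsection{Proof of Corollary~\ref{cor:frequencies}}
We may assume that some eigenfunction vanishes on $\Sigma$, and hence so does
a nonzero $\varphi_\eta$. The differences of the frequencies of $\varphi_\eta$
lie in $\Gamma_0=W\cap\Z^d$. They span $W$, because any vector orthogonal to
all of them belongs to $V$, by the last paragraph of the proof of
Lemma~\ref{lem:subsums}. So $W/\Gamma_0$ is a flat torus, of dimension at
least two since $\Sigma$ is not flat.

Translations do not change frequencies, so assume that $0\in\Sigma$. Near $0$,
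$\Sigma$ coincides with $\Sigma_0+V$ for a small connected hypersurface
$\Sigma_0$ of $W$. A vector of $W$ which is everywhere tangent to $\Sigma_0$
is tangent to $\Sigma$ near $0$, hence everywhere by analyticity, and so lies
in $V\cap W=\{0\}$. By Theorem~\ref{thm:cylinder}, there is therefore a bound
$C_\Sigma$ for the lengths of the frequencies of eigenfunctions on
$W/\Gamma_0$ that vanish on $\Sigma_0$.

Now let $\varphi$ be any eigenfunction vanishing on $\Sigma$. The restriction
to $W$ of a nonzero component $\varphi_\eta$ is $\Gamma_0$-periodic and
vanishes on $\Sigma_0$. Its frequencies are the vectors $\xi-\eta$, where
$\xi$ runs over the frequencies of $\varphi_\eta$, and they have the common
length $(\lambda^2-|\eta|^2)^{1/2}$. It is thus an eigenfunction on
$W/\Gamma_0$, and $\dist(\xi,V)=|\xi-\eta|\leq C_\Sigma$. \qed

\end{document}
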